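\documentclass{article}

\usepackage{amsmath,amsthm,amssymb,geometry,tikz,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\ve}[1]{\mathbf{#1}}
\newcommand{\sd}{\mathbin{\triangle}}

\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\title{On the Hardness of Approximating Circuit Distances and Diameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A circuit walk moves through a polytope by maximal steps along potential edge directions. Borgwardt, Grewe, Kafer, Lee, and Sanit\`a proved that it is NP-hard to decide whether two steps lead from the zero flow to the full flow in the $0/1$-circulation polytope of a digraph with all in- and out-degrees equal to $2$.

We show that, for the same polytopes and the same pair of vertices, it is NP-hard to distinguish distance $2$ from distance greater than $m^{1-\e}$, where $m$ is the number of arcs and $\e>0$ is arbitrary. The same gap holds for sign-compatible walks and decompositions, and on perfect matching polytopes of bipartite graphs of maximum degree $3$. For the latter polytopes, we further prove that it is $\Pi_2^p$-hard to distinguish diameter at most $22$ from diameter greater than $m^{1-\e}$. This applies to both the circuit diameter and the combinatorial diameter, for which only a factor $1+\delta$, for some small $\delta>0$, had been ruled out. The exponent in each gap is optimal.
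\end{abstract}

\noindent{\bf Keywords:} circuits, circuit walks, sign-compatibility, diameter, inapproximability\\
{\bf MSC2020:} 52B05, 68Q17, 90C60

\section{Introduction}

The simplex method follows the edges of a polytope, and a circuit augmentation scheme follows the larger set of its circuits. The distance between two vertices and the diameter of the polytope bound the number of steps of such methods from below. Both quantities are hard to compute exactly. We are interested in how well they can be approximated, and we show that, even for flow and matching polytopes, one cannot do much better than the trivial estimate.

We begin with definitions and earlier work, and state our results in Section~\ref{sec:contributions}. Vectors are set in bold. Graphs have \emph{nodes} and polytopes have \emph{vertices}. Dipaths and dicycles do not repeat nodes.

\paragraph{Circuits and Circuit Walks.}
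We use the standard notions; see \cite{bfh,bgkls}.

\begin{defn}
Let $P=\{\ve x\in\R^d: A\ve x=\ve b,\ B\ve x\le\ve d\}$ be a rational polytope. A \emph{circuit} is a nonzero vector $\ve g\in\ker(A)$ with coprime integer entries such that $B\ve g$ has inclusion-minimal support among all nonzero vectors of $\ker(A)$. A \emph{circuit step} leads from $\ve x\in P$ to $\ve x+\lambda\ve g$, where $\ve g$ is a circuit and $\lambda>0$ is maximal subject to $\ve x+\lambda\ve g\in P$. A \emph{circuit walk} is a sequence of circuit steps.
\end{defn}

The \emph{circuit distance} from a vertex $\ve x$ to a vertex $\ve y$ is the least number of steps in a circuit walk from $\ve x$ to $\ve y$. Its maximum over all pairs of vertices is the \emph{circuit diameter}. A \emph{sign-compatible circuit decomposition} writes $\ve y-\ve x=\sum_i\lambda_i\ve g_i$ with $\lambda_i>0$ and circuits $\ve g_i$ for which all $B\ve g_i$ lie in one orthant. A walk is \emph{sign-compatible} if its steps form such a decomposition. The \emph{geometric distance} for a $p$-norm is the minimum of $\sum_i\lVert\lambda_i\ve g_i\rVert_p$ over all circuit walks from $\ve x$ to $\ve y$.

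The \emph{$0/1$-circulation polytope} of a digraph $G$ with incidence matrix $A_G$ is $\{\ve x: A_G\ve x=\ve 0,\ \ve 0\le\ve x\le\ve 1\}$. If $G$ is Eulerian, then the \emph{full flow} $\ve 1$ is a vertex. The \emph{perfect matching polytope} of a bipartite graph with incidence matrix $A$ is $\{\ve x:A\ve x=\ve 1,\ \ve x\ge\ve 0\}$. For both, $m$ denotes the number of arcs or edges.

\begin{prop}[\cite{bgkls,cs,chvatal}]\label{prop:steps}
\leavevmode
\begin{enumerate}
\item The circuits of a $0/1$-circulation polytope are the signed incidence vectors of the cycles of the underlying undirected graph. The circuit steps at a vertex $\ve x$ have $\lambda=1$ and correspond to the dicycles of the residual network, which arises by reversing all arcs $e$ with $\ve x(e)=1$.
\item In the perfect matching polytope of a bipartite graph, the circuit steps at a matching $M$ lead exactly to the perfect matchings $M'$ for which $M\sd M'$ is one cycle. These are also the neighbors of $M$ in the graph of the polytope.
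\end{enumerate}
\end{prop}

For matching polytopes we therefore speak simply of \emph{distance} and \emph{diameter}. Complementing the coordinates of one perfect matching turns such a polytope into the $0/1$-circulation polytope of an orientation of the same graph, so hardness results transfer to that class.

\paragraph{Hardness of Short Walks.}
Distances are NP-hard to compute on bipartite matching and perfect matching polytopes \cite{ach,dks,ikkko}. Borgwardt, Grewe, Kafer, Lee, and Sanit\`a \cite{bgkls} considered digraphs in which all in- and out-degrees are $2$; we call these \emph{$2$-regular}. They showed that the circuit distance from $\ve 0$ to $\ve 1$ is $2$ if and only if the digraph decomposes into two Hamiltonian dicycles, which is NP-complete to decide \cite{peroche}. They derived the hardness of the sign-compatible and geometric variants, and raised the question of approximability.

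For perfect matching polytopes of bipartite graphs of maximum degree $3$, Cardinal and Steiner \cite{cs} ruled out constant factors unless $\mathrm P=\mathrm{NP}$, and a factor of order $\log m/\log\log m$ under the Exponential Time Hypothesis. Cardinal, Mann, Suzuki, Suzuki, Tamura, and Zhou \cite{cmsstz} obtained NP-hardness of a factor $(1-\e)\ln d$ for edge walks in $0/1$-polytopes in $\R^d$ with $O(d)$ inequalities. Black, N\"obel, and Steiner \cite{bns} proved NP-hardness of a factor $m^{1-\e}$ for monotone circuit walks in polygons with $m$ edges. Their reduction is from a subset-sum problem, and it does not apply to edge walks or to totally unimodular systems.

\paragraph{Hardness of Diameters.}
Computing the combinatorial diameter is NP-hard \cite{ft,sanita}, also for simple polytopes \cite{bs}. N\"obel and Steiner \cite{ns} proved NP-hardness for bipartite perfect matching polytopes, and thereby for the circuit diameter. Wulf \cite{wulf} showed that, for these polytopes, the decision problem is $\Pi_2^p$-complete and that a factor $1+\delta$ is NP-hard to achieve for some $\delta>0$. He asked whether every constant factor can be excluded.

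\subsection{Contributions}\label{sec:contributions}

Throughout, $0<\e<1$ is an arbitrary constant. Our first result keeps the polytopes and the vertices of \cite{bgkls}, and widens the gap between $2$ and $3$ steps to a nearly linear one.

\begin{thm}\label{thm:flow}
Given a $2$-regular digraph $G$ with $m$ arcs and without loops or parallel arcs, it is NP-hard to distinguish between the following cases.
\begin{enumerate}
\item $G$ decomposes into two Hamiltonian dicycles. In particular, there is a sign-compatible circuit walk with $2$ steps from $\ve 0$ to $\ve 1$.
\item Every circuit walk from $\ve 0$ to $\ve 1$, and every sign-compatible circuit decomposition of $\ve 1$, has more than $m^{1-\e}$ steps.
\end{enumerate}
\end{thm}

Hence none of the problems \textsc{Circ-Dist}, \textsc{SCM-Circ-Dist}, and \textsc{SC-Decomp-Dist} of \cite{bgkls} can be approximated within $m^{1-\e}$ unless $\mathrm P=\mathrm{NP}$. It also follows that, for every fixed $k\ge2$, it is NP-hard to decide whether a sign-compatible decomposition into at most $k$ circuits exists. For geometric distances, we determine the threshold for every $p$-norm.

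\begin{cor}\label{cor:norm}
Let $1<p\le\infty$. On $0/1$-circulation polytopes, the geometric distance for the $p$-norm can be approximated within $m^{1-1/p}$ in polynomial time. For $\e<1-1/p$, approximation within $m^{1-1/p-\e}$ is NP-hard.
\end{cor}

Our main result concerns the diameter. It answers the question of Wulf and strengthens both of his theorems.

\begin{thm}\label{thm:diam}
Given a bipartite graph of maximum degree $3$ with $m$ edges, it is $\Pi_2^p$-hard to distinguish whether the diameter of its perfect matching polytope is at most $22$ or greater than $m^{1-\e}$. In particular, deciding whether this diameter is at most $22$ is $\Pi_2^p$-complete.
\end{thm}

The same construction gives the optimal exponent in the setting of Cardinal and Steiner.

\begin{thm}\label{thm:match}
Given a bipartite graph of maximum degree $3$ with $m$ edges, a perfect matching $M$, and a linear objective with a unique optimal perfect matching $M'$, it is NP-hard to distinguish whether two strictly improving steps lead from $M$ to $M'$ or the distance from $M$ to $M'$ is greater than $m^{1-\e}$.
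\end{thm}

In all of these polytopes, the difference of two vertices splits into at most $m$ edge-disjoint cycles, which form a sign-compatible walk. So the factor $m$ is trivial to achieve, and the exponents above cannot be increased.

We build on several known ideas. Our switch is a variant of the one that Fortune, Hopcroft, and Wyllie \cite{fhw} used for the directed two-disjoint-paths problem, and we use it to express forbidden pairs in the sense of \cite{gmo}. Bj\"orklund, Husfeldt, and Khanna \cite{bhk} combined many copies of a two-disjoint-paths instance to obtain a polynomial gap for longest paths. Flipping many cycles at once, by traversing a long cycle back and forth, appears in \cite{ach,cs,ikkko}. Wulf \cite{wulf} encoded universal variables in the choice of a perfect matching. The main new ingredient is a gadget that can be crossed from \emph{every} perfect matching in a yes-instance, including the matchings that destroy its switches.

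We prove Theorem~\ref{thm:flow} and Corollary~\ref{cor:norm} in Section~\ref{sec:distance}, and Theorems~\ref{thm:diam} and~\ref{thm:match} in Section~\ref{sec:diameter}. Section~\ref{sec:conclusion} lists open questions.

\section{Approximating the Shortest Circuit Walk is Hard}\label{sec:distance}

We arrange many copies of a gadget in a row. In a no-instance, no step can pass through a copy that is still in its initial state, so each step reaches at most two new copies. In Section~\ref{subsec:switch} we describe the switch on which both of our gadgets are based.

\subsection{Switches}\label{subsec:switch}

A \emph{switch} from a pair of nodes $(a,b)$ to a pair $(a',b')$ has six \emph{switch nodes} $w^c,f^c,g^c$, where $c\in\{0,1\}$. For both values of $c$, it has the arcs
\[
a\to w^c\to b,\qquad w^c\to f^c\to a',\qquad b'\to g^c\to w^{1-c},\qquad f^c\to g^c ;
\]
see Figure~\ref{fig:switch}. When a switch is part of a larger digraph, no further arc will be incident to a $w$-node, leave an $f$-node, or enter a $g$-node. We call $f^c\to g^c$ \emph{strand $c$}. \emph{Route $c$} consists of the two disjoint dipaths
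\[
a\to w^c\to f^c\to a'\qquad\text{and}\qquad b'\to g^c\to w^{1-c}\to b .
\]
It contains all switch nodes except those of strand $1-c$. The two routes have no common arc.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[>=latex,scale=.9]
\foreach \nm/\ang/\lab/\inl/\outl in {w0/180/w^0/a/b, f0/120/f^0/\ast/a', g0/60/g^0/b'/\ast, w1/0/w^1/a/b, f1/-60/f^1/\ast/a', g1/-120/g^1/b'/\ast}{
  \node[circle,draw,inner sep=1pt] (\nm) at (\ang:1.3) {$\lab$};
  \node (i\nm) at ({\ang+14}:2.6) {$\inl$};
  \node (o\nm) at ({\ang-14}:2.6) {$\outl$};
  \draw[->] (i\nm) -- (\nm);
  \draw[->] (\nm) -- (o\nm);
}
\foreach \x/\y in {w0/f0,f0/g0,g0/w1,w1/f1,f1/g1,g1/w0}{\draw[->,very thick] (\x) -- (\y);}
\end{tikzpicture}
\caption{A switch. The nodes $a,b,a',b'$ are drawn twice. Stars mark the attachments of the strands.}
\label{fig:switch}
\end{figure}

\begin{lem}\label{lem:switch}
Let $P_1$ be a dipath that starts with $a\to w^c$, and let $P_2$ be a dipath that ends with $w^{c'}\to b$. Suppose that $P_1$ does not end and $P_2$ does not start at a switch node, and that the two dipaths share neither $a$, nor $b$, nor a switch node. Then $P_1$ starts and $P_2$ ends with the dipaths of route $c$.
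\end{lem}

\begin{proof}
We have $c'=1-c$. As $b$ lies on $P_2$, the node after $w^c$ on $P_1$ is $f^c$. As $a$ lies on $P_1$, the node before $w^{1-c}$ on $P_2$ is $g^c$. Now neither dipath can use $f^c\to g^c$. So $P_1$ continues to $a'$, and $P_2$ comes from $b'$.
\end{proof}

Let $R$ be a digraph in which some arcs are labeled by Boolean literals. Assume that the complement of each label also occurs as a label. The \emph{switches of $R$} are defined as follows. For each ordered pair $(e_0,e_1)$ of arcs with complementary labels, we take one switch and insert its strand $c$ into $e_c$, that is, we subdivide $e_c$ by $f^c$ and $g^c$ in this order. The strands on one arc are placed in series, in any order. Each labeled arc receives at least two strands.

A set $S$ of arcs of $R$ is \emph{consistent} if no two of its labels are complementary. Thus $S$ is consistent if and only if every switch has a route that avoids the strands on the arcs of $S$.

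\subsection{Hardness of Circuit Distance}

A \emph{block} is a digraph with four distinct terminals $a,b,a',b'$. The terminals $a,b'$ have two outgoing and no incoming arcs, the terminals $b,a'$ have two incoming and no outgoing arcs, and all other nodes have in- and out-degree $2$. A \emph{passage} is a pair of node-disjoint dipaths, one from $a$ to $a'$ and one from $b'$ to $b$. It is \emph{spanning} if it contains all nodes.

We join blocks \emph{in series} by identifying $a',b'$ of each block with $a,b$ of the next. An identified $a$-terminal can only be traversed forward, and an identified $b$-terminal only backward. So a passage of the resulting block is the same as a choice of a passage in each constituent.

\begin{lem}\label{lem:block}
Given a $2$-regular digraph $J$, one can construct in polynomial time a block $K$ without loops or parallel arcs that has the following property. If $J$ decomposes into two Hamiltonian dicycles, then $K$ has two arc-disjoint spanning passages. Otherwise, $K$ has no passage.
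\end{lem}

\begin{proof}
We may assume that $J$ is loopless and has nodes $1,\ldots,h$ with $h\ge2$. Split each node into a tail copy and a head copy. The resulting bipartite graph is a disjoint union of even cycles. Give each of these cycles its own variable, and label its arcs alternately by the variable and its negation. Under any assignment, the true arcs of $J$ form a spanning collection of disjoint dicycles, and so do the false arcs. Every partition of the arcs into two such collections arises in this way.

For $2\le j\le h$, let $J_j$ be the block obtained from $J$ by splitting node $1$ into $a,b$ and node $j$ into $a',b'$. Its true arcs contain a passage if and only if $1$ and $j$ lie on the same true dicycle of $J$. Let $\bar J_j$ be a copy of $J_j$ with all labels complemented, and let $R$ be all blocks $J_j$ and $\bar J_j$ in series. The true arcs of $R$ contain a passage if and only if both the true and the false arcs of $J$ form Hamiltonian dicycles. In that case, the true arcs of $R$ form a spanning passage, and so do its false arcs.

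To obtain $K$, place the switches of $R$ in series, identify the last pair $(a',b')$ with the terminals $a,b$ of $R$, and insert the strands. Each $f$-node gains one incoming arc and each $g$-node gains one outgoing arc, so $K$ is a block. It has no parallel arcs because every arc of $R$ is subdivided.

Suppose that $J$ has a decomposition, and fix the corresponding assignment. Take the true arcs of $R$ and, in each switch, the route that contains the strand on a false arc. This gives a spanning passage of $K$. Exchanging true and false gives a second one that is arc-disjoint from the first.

Conversely, consider a passage of $K$. By repeated use of Lemma~\ref{lem:switch}, it follows a route in every switch. These routes contain all $w$-nodes and all terminals of the switches. What remains is therefore a passage of $R$ that avoids one strand of each switch. Its arcs are consistent, so they are all true under some assignment. Hence $J$ has a decomposition.
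\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
It is NP-complete to decide whether a $2$-regular digraph $J$ decomposes into two Hamiltonian dicycles \cite{peroche}. Let $K$ be the block from Lemma~\ref{lem:block}, and let $\kappa$ be its number of arcs. Join $N=(3\kappa)^{\lceil1/\e\rceil}$ copies of $K$ in series. Then identify the two terminals of the first end with each other, and likewise the two terminals of the last end. The resulting digraph $G$ is $2$-regular, has no loops or parallel arcs, and satisfies
\begin{equation}\label{eq:N}
m^{1-\e}\le(\kappa N)^{1-\e}\le \kappa N/N^{\e}\le N/3 .
\end{equation}

If $J$ has a decomposition, then the two spanning passages, repeated in all copies, give two arc-disjoint Hamiltonian dicycles of $G$.

Suppose that $J$ has no decomposition. Call a copy \emph{untouched} as long as no step of a given walk from $\ve 0$ has changed any of its arcs. Consider a step whose dicycle has arcs in copies $p$ and $q$, and let $p<i<q$. The dicycle contains two node-disjoint dipaths across copy $i$, one in each direction. If copy $i$ were untouched, its arcs would have their original orientation in the residual network, and these dipaths would form a passage of $K$. So among the copies that a step changes, only the first and the last can have been untouched. A walk to $\ve 1$ changes every copy, and thus has at least $N/2>m^{1-\e}$ steps.

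The circuits of a sign-compatible decomposition of $\ve 1$ are nonnegative, so they are dicycles of $G$, and they cover all arcs. By the same argument, each of them has arcs in at most two copies. Again there are at least $N/2$ of them.
\end{proof}

\subsection{Hardness of Geometric Circuit Distance}

\begin{proof}[Proof of Corollary~\ref{cor:norm}]
Let the vertices $\ve x$ and $\ve y$ differ in $r\le m$ coordinates. Every walk between them has total length at least $\lVert\ve y-\ve x\rVert_p=r^{1/p}$. The arcs on which they differ split into dicycles of the residual network at $\ve x$, and these give a walk of total length at most $r$. The ratio is at most $m^{1-1/p}$.

For hardness, apply Theorem~\ref{thm:flow} with $\e/2$. In the first case, the geometric distance is at most $2m^{1/p}$. In the second, it exceeds $m^{1-\e/2}$, because each step has norm at least $1$. For large $m$, the ratio exceeds $m^{1-1/p-\e}$.
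\end{proof}

\section{Approximating the Diameter is Hard}\label{sec:diameter}

In Section~\ref{subsec:chain}, we reduce the diameter of a row of gadgets to a property of a single gadget. We construct the gadget in Section~\ref{subsec:gadget}. Sections~\ref{subsec:reach} and~\ref{subsec:connect} analyze its perfect matchings, and Section~\ref{subsec:proofs} completes the proofs.

\subsection{Chains of Bipartite Graphs}\label{subsec:chain}

Let $H$ be a bipartite graph with a perfect matching, and let $u^+$ and $v^-$ be nonadjacent nodes on opposite sides. A \emph{crossing} is a cycle of $H$ through both $u^+$ and $v^-$. The \emph{crossing graph} $\Gamma$ has the perfect matchings of $H$ as its nodes. Two of them are adjacent if their symmetric difference is a crossing.

\begin{lem}\label{lem:chain}
For every $N$, one can construct a bipartite graph $G_N$ of maximum degree $3$ with $O(N|E(H)|^2)$ edges whose perfect matchings correspond to the $N$-tuples of perfect matchings of $H$, such that the following hold in its perfect matching polytope.
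\begin{enumerate}
\item If $M_i$ and $M_i'$ are adjacent in $\Gamma$ for all $i$, then $(M_1,\ldots,M_N)$ and $(M_1',\ldots,M_N')$ are adjacent.
\item If $M$ is isolated in $\Gamma$ and $M'\neq M$, then $(M,\ldots,M)$ and $(M',\ldots,M')$ have distance at least $N/2$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $N$ copies of $H$. For each $i<N$, delete $v^-$ from copy $i$ and $u^+$ from copy $i+1$, and add all edges between the former neighbors of the one and the former neighbors of the other. We call these edges the $i$-th \emph{join}. The graph remains bipartite. The first $i$ copies together have a surplus of one node on the side of $u^+$, and all edges that leave them are incident to that side. So every perfect matching has exactly one edge in each join. This edge specifies a partner for each of the two deleted nodes, which gives the bijection with $N$-tuples.

If we delete one node from each of two disjoint cycles and connect the two resulting paths at both ends, we obtain one cycle. Applying this at each join proves the first claim.

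For the second claim, let two adjacent tuples differ in positions $p$ and $q$, and let $p<i<q$. Their symmetric difference is a cycle that meets copies $p$ and $q$. It has at most two edges in each join, so it meets copy $i$ in two disjoint paths from one join to the other. Thus the $i$-th entries differ by a crossing, and neither of them is $M$. Each step therefore changes at most two entries that are equal to $M$.

It remains to lower the degrees. Replace a node of degree at least $4$ by a path with three nodes, attach two of its edges to one end of the path, and attach the others to the other end. Each perfect matching extends uniquely, and the number of cycles in a symmetric difference does not change. Repeating this gives maximum degree $3$ and increases the number of edges by a constant factor.
\end{proof}

\subsection{The Gadget}\label{subsec:gadget}

We reduce from the $\Pi_2^p$-complete problem of deciding a sentence $\forall\xi_1,\ldots,\xi_s\,\exists\eta\;\varphi(\xi,\eta)$, where $\eta$ is a list of variables and $\varphi$ is in conjunctive normal form \cite{stockmeyer,wrathall}. We assume $s\ge1$. We add a new existential variable $\zeta$, and for every variable we add the clause consisting of its two literals. Let $t$ be the resulting number of clauses.

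\paragraph{The Labeled Digraph.}
The digraph $R$ has nodes $\rho$, $p_1,q_1,\ldots,p_s,q_s$, and $c_0,\ldots,c_t$. We write $v=c_t$, $p_{s+1}=c_0$, and $q_0=\rho$. For $1\le j\le s$ and $1\le l\le t$, it has the following arcs:
\begin{itemize}
\item the unlabeled arcs $p_j\to q_j$ and $q_j\to p_j$;
\item $p_j\to p_{j+1}$ with label $\neg\xi_j$, and $q_j\to p_{j+1}$ with label $\xi_j$;
\item $\rho\to p_1$, $v\to q_s$, $p_j\to q_{j-1}$, and $q_j\to q_{j-1}$, all with label $\zeta$;
\item for each literal of the $l$-th clause, an arc $c_{l-1}\to c_l$ labeled by that literal.
\end{itemize}
We call the nodes of $R$ other than $\rho$ and $v$ \emph{inner nodes}. Let $k$ be the number of switches of $R$, and note that $k\ge s$. Set $n=3k+10$.

\paragraph{The Digraph $D$.}
For $0\le i\le n$, \emph{level $i$} consists of two nodes $a_i,b_i$ and the \emph{rung} $a_i\to b_i$. For $1\le i\le n$, \emph{stage $i$} connects $(a_{i-1},b_{i-1})$ to $(a_i,b_i)$. Stages $2,\ldots,k+1$ are the switches of $R$. Every other stage is \emph{plain}: it consists of the arcs $a_{i-1}\to a_i$ and $b_i\to b_{i-1}$. We add $R$ with the strands inserted, where $a_n$ takes the outgoing arc of $\rho$ and $b_n$ takes its incoming arcs. We also add a node $u$ with the arcs
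\[
b_0\to u,\qquad u\to a_0,\qquad u\to b_0 .
\]
Finally, let
\[
X=\{b\text{-nodes}\}\cup\{g\text{-nodes}\}\cup\{v\},\qquad Y=\{a\text{-nodes}\}\cup\{f\text{-nodes}\}\cup\{v\}.
\]
For each $i$, we add \emph{access arcs} from all nodes of $X\setminus\{b_i\}$ to $a_i$, and from $b_i$ to all nodes of $Y\setminus\{a_i\}$. This completes $D$. The access arcs will be useless while the levels and switches are intact, and will provide a crossing as soon as they are not.

We use the following table throughout. The switch nodes in it belong to stage $i$.
\begin{center}
\small
\begin{tabular}{c|l|l}
node & in-neighbors & out-neighbors\\ \hline
$a_i$ & $X\setminus\{b_i\}$; $a_{i-1}$ or the $f$-nodes of stage $i$ & $b_i$; $a_{i+1}$ or the $w$-nodes of stage $i+1$\\
$b_i$ & $a_i$; $b_{i+1}$ or the $w$-nodes of stage $i+1$ & $Y\setminus\{a_i\}$; $b_{i-1}$ or the $g$-nodes of stage $i$\\
$w^c$ & $a_{i-1}$, $g^{1-c}$ & $b_{i-1}$, $f^c$\\
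$f^c$ & $w^c$, all $b$-nodes, one node along $R$ & $g^c$, $a_i$\\
$g^c$ & $f^c$, $b_i$ & $w^{1-c}$, all $a$-nodes, one node along $R$
\end{tabular}
\end{center}
At level $0$, the three arcs at $u$ take the place of stage $0$. At level $n$, an arc from $a_n$ to an $f$-node and two arcs from $g$-nodes to $b_n$ take the place of stage $n+1$. All in-neighbors of $v$ lie in $X$.

\paragraph{The Bipartite Graph $H$.}
The graph $H$ has nodes $x^+,x^-$ and an edge $x^+x^-$ for each node $x$ of $D$, and an edge $x^+y^-$ for each arc $x\to y$. The nodes $u^+$ and $v^-$ are not adjacent.

A perfect matching of $H$ has the form $M_\sigma=\{x^+\sigma(x)^-\}$ for a permutation $\sigma$ whose nontrivial cycles are dicycles of $D$. We call $\sigma$ a \emph{state} and identify it with this set of disjoint dicycles. A node $x$ is \emph{idle} if $\sigma(x)=x$, and \emph{busy} otherwise. We write $\pi=\sigma^{-1}$ and call $\pi(x)$ the \emph{predecessor} of $x$, also when $x$ is idle.

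Alternating cycles are described by a digraph $D_\sigma$ on the nodes of $D$, in which $x$ stands for the matching edge $\pi(x)^+x^-$. For $x\ne y$, it has the arc
\[
x\Rightarrow y\qquad\text{if }\ \pi(x)=y\ \text{ or }\ \pi(x)\to y\text{ is an arc of }D .
\]
The $M_\sigma$-alternating cycles correspond to the dicycles of $D_\sigma$. Flipping one makes $\pi(x)$ the new predecessor of $y$ for each of its arcs $x\Rightarrow y$. It is a crossing if and only if it contains $\sigma(u)$ and $v$.

A state is \emph{active} if $\sigma(u)=a_0$. In any other state, $u$ is idle or lies on the cycle $(u\ b_0)$. A state is \emph{basic} if all of its busy nodes are inner nodes. A basic state consists of some of the cycles $(p_j\ q_j)$. We associate to it the assignment in which $\xi_j$ is true if and only if $(p_j\ q_j)$ is present.

\begin{lem}\label{lem:basic}
A basic state has a neighbor in $\Gamma$ if and only if its assignment extends to a satisfying assignment of $\varphi$. In that case, it has a crossing that contains $b_0\Rightarrow u\Rightarrow a_0$, and hence an active neighbor.
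\end{lem}

\begin{proof}
Here $D_\sigma$ arises from $D$ by exchanging the tails of the labeled arcs that leave $p_j$ and $q_j$, for each true $\xi_j$. So the arc from $p_j$ toward $p_{j+1}$ in $D_\sigma$ carries the true literal of $\xi_j$.

Consider a crossing, and let $P_1$ and $P_2$ be its parts from $u$ to $v$ and from $v$ to $u$. The only in-neighbor of $u$ is $b_0$, so $b_0\in P_2$ and $a_0\in P_1$. Suppose that $a_i\in P_1$ and $b_i\in P_2$ for some $i<n$. The crossing cannot use the rung, so $P_1$ leaves $a_i$ and $P_2$ enters $b_i$ through stage $i+1$. It follows that $a_{i+1}\in P_1$ and $b_{i+1}\in P_2$; for a switch we use Lemma~\ref{lem:switch}. Thus the crossing runs through all stages and follows a route in each switch.

The rest of the crossing is a dipath from $a_n$ through $v$ to $b_n$. Its interior avoids all $a$-, $b$-, and $w$-nodes, and one strand of each switch. Hence it follows arcs of $R$, and their labels are consistent. On its way to $v$, the dipath $P_1$ first enters each pair $\{p_j,q_j\}$ at $p_j$. On its way back, $P_2$ first enters this pair at $q_j$. So $P_1$ does not contain $q_j$, and it proceeds from $p_j$ to $p_{j+1}$ along the arc with the true literal of $\xi_j$. Afterward it uses one literal from each clause. Therefore the assignment extends to a satisfying one.

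Conversely, fix a satisfying extension in which $\zeta$ is true. Follow true arcs through $a_n$, $p_1,\ldots,p_s$, $c_0,\ldots,c_t$, $q_s,\ldots,q_1$, $b_n$. These arcs are consistent, so each switch has a route that avoids them. These routes, the plain stages, and $b_0\Rightarrow u\Rightarrow a_0$ complete a crossing.
\end{proof}

\subsection{Reaching an Active State}\label{subsec:reach}

We show that every state that is not basic has a crossing, regardless of $\varphi$. A dipath of $D_\sigma$ is \emph{open} if it contains $\sigma(u)$, its first node lies in $Y$, and the predecessor of its last node lies in $X$. The plain stages after the switches allow us to close such dipaths.

\begin{lem}\label{lem:close}
Let $P$ be an open dipath in which no node other than the first belongs to one of the levels $k+2,\ldots,n-1$. Then $P$ is contained in a crossing.
\end{lem}

\begin{proof}
Let $y$ be the first node of $P$ and $x$ the last. There are $2k+7$ indices $j$ with $k+3\le j\le n-1$. For each of them, $\pi(a_j)\in\{a_{j-1},a_j\}\cup X$. For at most $2k+1$ of them, $\pi(a_j)$ is a $g$-node or $v$. For each remaining index, we define a dipath called a \emph{jump}.

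If $\pi(a_j)$ is a $b$-node, the jump is the single node $a_j$. If $\pi(a_j)=a_l$, the jump is $a_j\Rightarrow b_l$. In this case $\pi(b_l)\in\{b_l,b_{l+1}\}$, because $a_l$ is already the predecessor of $a_j$. Since $\pi$ is injective, we obtain at least six pairwise disjoint jumps, and their last nodes have distinct $b$-nodes as predecessors.

By the access arcs, a node $z$ outside a jump with $\pi(z)\in X$ has an arc to its first node $a_j$, unless $\pi(z)=b_j$. If the last node of a jump has predecessor $b_l$, then it has an arc to every node of $Y\setminus\{a_l\}$ outside the jump. Note that $\pi(x),\pi(v)\in X$. At most one jump contains $y$, at most one other cannot be entered from $x$, at most one other cannot be entered from $v$, and at most one other cannot be left toward $y$. So two jumps $J_1,J_2$ have none of these defects. If $v\in P$, then $P,J_1$ form a crossing. Otherwise $P,J_1,v,J_2$ do.
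\end{proof}

\begin{lem}\label{lem:reach}
A state that contains $(u\ b_0)$ is adjacent in $\Gamma$ to a state in which $u$ is idle. A state in which $u$ is idle and that is not basic is adjacent in $\Gamma$ to an active state.
\end{lem}

\begin{proof}
If $(u\ b_0)$ is present, then $\sigma(a_0)\in\{a_0,a_1\}$, and $\sigma(a_0)\Rightarrow b_0\Rightarrow u$ is open. By Lemma~\ref{lem:close}, it lies on a crossing. Flipping this crossing makes $u$ idle.

Now let $u$ be idle, and let $\sigma$ not be basic. Then some $a$-node, $b$-node, or switch node is busy, since otherwise $v$ would be idle too. It suffices to find a crossing that contains $u\Rightarrow a_0$.

Scan the levels and stages in the order level $0$, stage $1$, level $1$, and so on, looking at the $w$-nodes of a switch before its strands. Stop at the first busy node. Up to that point, we grow a dipath $Q$ of idle nodes at both ends. We begin with $Q=u$, append each $a_i$, prepend each $b_i$, and follow route $0$ through each switch that has no busy node. We first extend $Q$ to an open dipath $P$.

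\smallskip
\textbf{Case 1:} We stop at a node $w^c$ of stage $i$. Then $Q$ leads from $b_{i-1}$ to $a_{i-1}$. These nodes are idle, so $\sigma(w^c)=f^c$ and $\pi(w^c)=g^{1-c}$. The dipath $P=f^c,Q,w^c$ is open.

\smallskip
\textbf{Case 2:} We stop in a pair $(x,y)$ that is a level $(a_i,b_i)$, or a strand $(f^c,g^c)$ of stage $i$. For a strand, we first append $w^c$ and prepend $w^{1-c}$ to $Q$. Now $D$ has an arc from the last node of $Q$ to $x$ and an arc from $y$ to the first node of $Q$. It has the arc $x\to y$, but not $y\to x$. Hence the following is a dipath of $D_\sigma$:
\[
P=\begin{cases}
\sigma(y),\,Q,\,x & \text{if $x$ and $y$ are busy,}\\
\sigma(x),\,y,\,Q,\,x & \text{if only $x$ is busy,}\\
\sigma(y),\,Q,\,x,\,y & \text{if only $y$ is busy.}
\end{cases}
\]
All nodes scanned earlier are idle. By the table, the predecessor of the last node lies in $X$, except in the following situations, which we repair.
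\begin{itemize}
\item The last node is $b_i$, and $\pi(b_i)$ is a $w$-node. Append this $w$-node. Its predecessor is a $g$-node, because $a_i$ is idle.
\item The last node is $f^c$, and $\pi(f^c)$ is an inner node. Append $\pi(f^c)$, and then $\pi^2(f^c)$ if that node is inner too. The new last node has a $g$-node as its predecessor.
\item The last node is $f^c$, and $\pi(f^c)=a_n$. Append $b_n$. Its predecessor is $b_n$ or a $g$-node.
\end{itemize}
Similarly, the first node $z$ lies in $Y$, except in the following situations.
\begin{itemize}
\item $z=\sigma(a_i)$ is a $w$-node. Prepend $\sigma(z)$. It is an $f$-node, because $b_i$ is idle.
\item $z=\sigma(g^c)$ is an inner node. Prepend $\sigma(z)$, and then $\sigma^2(z)$ if $\sigma(z)$ is inner too. The new first node is an $f$-node.
\item $z=\sigma(g^c)=b_n$. Prepend $\sigma(a_n)$, which is $a_n$ or an $f$-node.
\end{itemize}
At most one end needs a repair. Indeed, both could need one only for a strand with two busy nodes. But each strand is directly preceded or followed by another strand on its arc of $R$, and on that side no repair is needed.

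The repairs do not repeat a node. An added node is busy, or it belongs to level $n$ while $Q$ stops at a switch. So it is not one of the idle nodes already on $P$. Nor is it the opposite end of $P$: appended nodes lie outside $Y$, and prepended nodes have predecessors outside $X$. Thus $P$ is an open dipath.

\smallskip
In both cases, $P$ contains $u\Rightarrow a_0$. If some switch node is busy, then the scan stops no later than stage $k+1$, and Lemma~\ref{lem:close} applies to $P$.

It remains to close $P$ when all switch nodes are idle. Then the scan stops at a level $i$, and no repair occurs. The first node $z$ of $P$ is an $a$-node or $v$. The predecessor of the last node is a $b$-node or $v$, so the last node has an arc to $v$ in $D_\sigma$. If $z=v$, this arc completes a crossing.

Otherwise $z=a_j$ for some $j$, and we append $v$. As $\pi(v)$ is a $b$-node or $v$, the arc $v\Rightarrow a_j$ completes a crossing unless $\pi(v)=b_j$. In this last case, $\pi(b_j)\in\{a_j,b_{j+1}\}$, and we use $v\Rightarrow b_j\Rightarrow a_j$. The busy node $b_j$ is not on $P$. It could only be the last node, but then $j=i$ and $a_i$ would be idle, whereas $z$ is busy.
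\end{proof}

\subsection{Connecting the Active States}\label{subsec:connect}

Let $\sigma^*$ be the active state whose only cycle is $(u\ a_0\ b_0)$. In any active state, the cycle through $u$ is this triangle, or it contains $b_1\to b_0\to u\to a_0\to a_1$. Let $D^*$ arise from $D$ by deleting $u,a_0,b_0$ and adding an arc $b_1\to a_1$ in place of this dipath. Active states then correspond to sets of disjoint dicycles of $D^*$, and $\sigma^*$ corresponds to the empty set. In this subsection, the cycles of a state are taken in $D^*$.

The \emph{pieces} of an active state are its cycles and the idle nodes of $D^*$. A \emph{tour} is a sequence of distinct pieces, each with a designated \emph{entry} and \emph{exit} node, such that $v$ is an entry and $D$ has arcs from $b_0$ to the first entry, from each exit to the next entry, and from the last exit to $a_0$. An idle node is its own entry and exit.

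\begin{lem}\label{lem:tour}
Let $\sigma$ be active, and let $\sigma'$ be obtained by deleting the cycles that occur in a tour. Then $\Gamma$ has a walk of length $2$ from $\sigma$ to $\sigma'$.
\end{lem}

\begin{proof}
Each deleted cycle $Z$ gives one cycle of $M_\sigma\sd M_{\sigma'}$. It contains $x^+$ and $x^-$ for all nodes $x$ of $Z$, as well as $b_0^-$ and $a_0^+$ if $Z$ uses the new arc $b_1\to a_1$. Let $y$ and $x$ be the entry and exit of $Z$. This cycle of $H$ consists of two paths from $y^-$ to $x^+$. One begins and ends with an edge of $M_\sigma$, and the other with an edge of $M_{\sigma'}$.

Let $C$ consist of the first of these paths for each cycle in the tour, the edge $x^-x^+$ for each idle node $x$ in the tour, the edges given by the arcs of the tour, and the path $a_0^-,u^+,u^-,b_0^+$. Define $C'$ in the same way with the second paths. The edges given by the arcs of the tour lie in neither matching. So $C$ is $M_\sigma$-alternating and $C'$ is $M_{\sigma'}$-alternating. Both are crossings, because $v$ is an entry. Finally, $C\sd C'=M_\sigma\sd M_{\sigma'}$, so $M_\sigma\sd C=M_{\sigma'}\sd C'$.
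\end{proof}

\begin{lem}\label{lem:active}
Every active state is joined to $\sigma^*$ by a walk of length exactly $8$ in $\Gamma$. Moreover, $\sigma^*$ lies on a triangle of $\Gamma$.
\end{lem}

\begin{proof}
We delete all cycles with four tours. A tour that contains no cycle still gives a walk of length $2$.

\textbf{Tour 1} consists of the piece that contains $v$, with entry and exit $v$. Afterward $v$ is idle.

\textbf{Tour 2} deletes all cycles that contain an $a$-node or a $b$-node. Consider such a cycle that avoids level $n$. If it has an $a$-node, take $a_j$ with $j$ maximal. After $a_j$, the cycle continues with $b_j$, or with a $w$-node and $b_j$, or with a $w$-node, an $f$-node, and a $g$-node. If it has no $a$-node, take $b_j$ with $j$ maximal. Going backward from $b_j$, we meet a $w$-node, a $g$-node, and an $f$-node. So we can assign one of the following types to the cycle:
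\begin{enumerate}
\item[(I)] its entry is an $f$-node and its exit is a $b$-node;
\item[(II)] its entry is $a_j$ and its exit is $b_j$, for some $j$;
\item[(III)] its entry is an $a$-node and its exit is a $g$-node.
\end{enumerate}
The tour visits the cycles of type (I), the cycles of type (II), level $n$, the node $v$, and the cycles of type (III), in this order. If $a_n$ and $b_n$ lie on one piece, we use it with entry $a_n$ and exit $b_n$. Otherwise, we use the piece of $a_n$ with entry and exit $a_n$, then the rung, and then the piece of $b_n$ with entry and exit $b_n$. All other connections are access arcs. A missing arc $b_j\to a_j$ is never needed, because each entry $a_j$ before $v$ is followed by the exit $b_j$.

\textbf{Tour 3} deletes all cycles that contain a switch node. All $a$- and $b$-nodes of $D^*$ are now idle, so each such cycle contains a whole strand. We use its $f$-node as the entry and its $g$-node as the exit. If these cycles are $Z_1,\ldots,Z_r$, then $r\le2k\le n$, and the tour is
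\[
Z_1,\ a_1,\ b_1,\ Z_2,\ a_2,\ b_2,\ \ldots,\ Z_r,\ a_r,\ b_r,\ v .
\]

\textbf{Tour 4} deletes the remaining cycles, which have the form $(p_j\ q_j)$. For each of them, let $(f,g)$ be the last strand on a labeled arc into $p_j$, and let $(f',g')$ be the first strand on a labeled arc out of $p_j$. All of these strands are idle. They are distinct, since each labeled arc has at least two strands. The tour consists of the sequences $f,g,(p_j\ q_j),f',g',a_j,b_j$, each with $p_j$ as the entry and exit of the cycle, followed by $v$.

For the triangle, we return to cycles of $D$. Let $\tau_1$ consist of $(u\ b_0)$ and $(a_0\ a_1\ b_1\ v)$, and let $\tau_2$ consist of $(a_0\ b_0\ v)$. The three crossings
\[
a_0\Rightarrow b_0\Rightarrow a_1\Rightarrow b_1\Rightarrow v\Rightarrow a_0,\qquad
u\Rightarrow v\Rightarrow b_1\Rightarrow a_1\Rightarrow b_0\Rightarrow u,\qquad
u\Rightarrow a_0\Rightarrow v\Rightarrow u
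\]
lead from $\sigma^*$ to $\tau_1$, from $\tau_1$ to $\tau_2$, and from $\tau_2$ to $\sigma^*$, respectively.
\end{proof}

\subsection{Hardness of Diameter and Distance}\label{subsec:proofs}

The graph $H$ has polynomial size. So $G_N$ has at most $\kappa N$ edges, where $\kappa$ is polynomial in the size of the sentence. We take $N=(3\kappa)^{\lceil1/\e\rceil}$. As in \eqref{eq:N}, this gives $N/2>m^{1-\e}$.

\begin{proof}[Proof of Theorem~\ref{thm:diam}]
Suppose that the sentence is false. By Lemma~\ref{lem:basic}, some basic state is isolated in $\Gamma$. By Lemma~\ref{lem:chain}, the diameter is at least $N/2$.

Suppose that the sentence is true. By Lemmas~\ref{lem:basic} and~\ref{lem:reach}, every state is within distance $2$ of an active state in $\Gamma$. By Lemma~\ref{lem:active}, any two states are therefore joined by a walk through $\sigma^*$ whose length is between $16$ and $20$. There are closed walks of lengths $2$ and $3$ at $\sigma^*$, and hence of every length at least $2$. So any two states are joined by a walk of length exactly $22$. Given two $N$-tuples of states, we follow such walks in all positions simultaneously. By Lemma~\ref{lem:chain}, this is a walk with $22$ steps in the polytope.

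Finally, the diameter is at most $22$ if and only if for all pairs of perfect matchings there exists a sequence of at most $22$ flips between them. This is a $\Pi_2^p$ condition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:match}]
We reduce from satisfiability. Given a formula, we treat its variables as existential, add one universal variable that does not occur in it, and construct $G_N$. Let $\sigma_0$ be the state without cycles, and let $\sigma_1$ consist of $(u\ b_0)$. Set $M=(\sigma_0,\ldots,\sigma_0)$ and $M'=(\sigma_1,\ldots,\sigma_1)$. Let $e$ be the edge $b_0^+u^-$ of the first copy. We maximize the objective that gives weight $m+1$ to $e$, weight $1$ to the other edges of $M'$, and weight $0$ to all remaining edges. Its unique optimum is $M'$.

If the formula is unsatisfiable, then $\sigma_0$ is isolated in $\Gamma$, and the distance from $M$ to $M'$ is at least $N/2$.

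Otherwise, Lemma~\ref{lem:basic} gives a crossing $C$ that leads from $\sigma_0$ to a state $\tau$ and contains the path $b_0^-,b_0^+,u^-,u^+$. This path and the edge $u^+b_0^-$ form $M_{\sigma_0}\sd M_{\sigma_1}$. Hence $M_\tau\sd M_{\sigma_1}$ arises from $C$ by replacing the path with that edge, and is a crossing too. By Lemma~\ref{lem:chain}, two steps lead from $M$ through $(\tau,\ldots,\tau)$ to $M'$. The first step improves the objective because it adds $e$. The second improves it because $M'$ is the unique optimum.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We determined the optimal exponent of approximation for circuit distances, their sign-compatible and geometric variants, and circuit and combinatorial diameters on $0/1$-circulation polytopes. For distances and diameters, the same exponent holds on bipartite perfect matching polytopes. Several questions remain.

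The distance $2$ in Theorems~\ref{thm:flow} and~\ref{thm:match} is best possible, since it is easy to recognize vertices that differ by one circuit. We do not expect the constant $22$ in Theorem~\ref{thm:diam} to be best possible, and we do not know whether it can be lowered to $2$.

Our reductions rest on the directed two-disjoint-paths problem, and the graphs that we construct are not planar in general. It would be interesting to know how well distances and diameters can be approximated for planar graphs. Our polytopes are also highly degenerate. Computing the diameter of a simple polytope is NP-hard \cite{bs}, but our methods do not give a polynomial gap for that class.

\end{document}
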